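\documentclass[a4paper,11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\tX}{\widetilde X}
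\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\AH}{AH}

\begin{document}

\title{The Ardakov--Wadsley Bound is Sharp in Type $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We give a criterion for a smooth mod $p$ representation to be admissible and apply it to a $p$-adic theta lift of the trivial representation. We deduce that, for $p\ge5$ and $n\ge4$, Iwasawa algebras of split type $D_n$ have finitely generated modules of canonical dimension $2n-3$. This is the lower bound of Ardakov and Wadsley, and it is smaller than the codimension of any closed subgroup of infinite index.
\end{abstract}

\section{Introduction}

Let $p\ge5$ be a prime and let $G$ be a compact $p$-adic Lie group. For a finite extension $K/\Q_p$ with valuation ring $R$ and residue field $k$, write $RG$ and $kG$ for the completed group algebras, and put $KG=RG[1/p]$. The size of a non-zero finitely generated $KG$-module $M$ is measured by its canonical dimension
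\[ d(M)=\dim G-\min\{j:\Ext^j_{KG}(M,KG)\neq0\}. \]
This is the Gelfand--Kirillov dimension of the admissible Banach representation that corresponds to $M$ under the duality of \cite{ST}. Suppose that the Lie algebra of $G$ is split simple, and let $2r$ be the least dimension of a non-zero coadjoint orbit. Ardakov and Wadsley proved that $d(M)\ge r$ whenever $M$ is infinite-dimensional \cite[Theorem A]{AW13}. We address the following question.

\begin{question}\label{Q}
Does $KG$ have a finitely generated module of canonical dimension $r$?
\end{question}

For enveloping algebras, modules of dimension $r$ are supplied by minimal representations, such as the metaplectic representation in Type $C$. Chang, Hellsten, Marcos Losada and Novac \cite{CHMN} proved that $KG$ acts faithfully on the affinoid completion of the metaplectic representation. Mann \cite{Mann} proved the same for all infinite-dimensional highest weight modules in Type $D$. Both papers build on \cite{AW14}. However, these completions are small as modules for the affinoid enveloping algebra, and they do not provide small finitely generated $KG$-modules.

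The usual source of such modules is induction from a closed subgroup $H$, which adds $\dim G/H$ to the dimension. This answers Question \ref{Q} in Type $A$. In every other type, all proper subalgebras have codimension greater than $r$, and we know of no earlier example attaining the bound. In Type $D_n$ we have $r=2n-3$, while the least codimension is $2n-2$. Our main result is proved in Section \ref{Sub:final}.

\begin{theorem}\label{Thm:main}
Let $p\ge5$ and $n\ge4$.
\begin{enumerate}
\item The split group $\Spin_{2n}(\Q_p)$ has a topologically irreducible admissible unitary Banach representation, over the unramified quadratic extension of $\Q_p$, of Gelfand--Kirillov dimension $2n-3$.
\item For every $K$ and every compact $G$ with split Lie algebra $\mathfrak{so}_{2n}(\Q_p)$, the least canonical dimension of an infinite-dimensional finitely generated $KG$-module is $2n-3$.
\end{enumerate}
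\end{theorem}

These modules are too small to be induced from a closed subgroup of infinite index. For the same reason, their reductions give supersingular representations.

\begin{corollary}\label{Cor:ss}
For $p\ge5$ and $n\ge4$, the group $\Spin_{2n}(\Q_p)$ has an irreducible admissible supersingular representation over $\overline\F_p$ of Gelfand--Kirillov dimension at most $2n-3$.
\end{corollary}

Admissible supersingular representations exist by \cite{HKV}, but that construction does not control their dimension. For recent dimension results in rank one, see \cite{Sor,ZH}.

Classically, the minimal representation of an even orthogonal group is a theta lift of the trivial representation of $\SL_2$ (see \cite{ZhuHuang}, and \cite{KS} for another model). We replace $\SL_2$ by the compact group $\Gamma$ of quaternions of norm one. We also replace the Weil representation by its analogue $\omega$ for a supersingular $p$-divisible group. Weil representations of this kind were introduced by Shin \cite{Shin}, following Mumford \cite{Mum}, and Section \ref{Sec:construct} is a variant of their construction. The difficulty is that $\omega$ is far from admissible for the orthogonal group, and it is not clear that $\pi=\omega^\Gamma$ is any better. Our tool for this is the Root Lemma of Section \ref{Sec:root}, which reduces admissibility to an ``almost finiteness'' statement over the completed group algebra of one root subgroup. The proof then has three steps.
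\begin{itemize}
\item In Section \ref{Sec:adm} we show that $\pi$ is admissible. The relevant invariants are computed by a family of rigid spaces over Drinfeld's half plane, and this family extends over $\PP^1$. This step is inspired by Scholze's finiteness theorem in \cite{Sch18}.
\item In Sections \ref{Sub:lower} and \ref{Sub:upper} we show that the characteristic variety of $\pi^\vee$ has an irreducible component of dimension exactly $2n-3$. It may have larger components as well.
\item In Section \ref{Sub:final} we use Auslander regularity to split off a submodule of this dimension in characteristic zero.
\end{itemize}
We do not answer Question \ref{Q} in the remaining types, or for $p\le3$.

\section{Constructing the Theta Lift}\label{Sec:construct}

From now on $k=\F_{p^2}$, $R=W(k)$ and $K=R[1/p]$. Give $\Q_p^{2n}$ the form $\langle t,t'\rangle=\sum_it_it'_{i^*}$, where $i^*=i\pm n$. Put
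\[ \g=\mathfrak{so}_{2n}(\Z_p),\qquad \G=\Spin_{2n}(\Q_p),\qquad G(m)=\exp(p^m\g),\qquad G=G(2). \]
Let $\m$ be the maximal ideal of $kG$. Then $\gr kG=\operatorname{Sym}(\g\otimes k)$, where $c\in\g$ is the symbol of $\exp(p^2c)-1$. The characteristic variety $\Ch(N)$ of a finitely generated $kG$-module $N$ is the support of $\gr N$. For a finitely generated $p$-torsion-free $RG$-module $\mathbf N$ we have $d(\mathbf N[1/p])=\dim\Ch(\mathbf N/p)$; see \cite[\S\S3, 10]{AW13}.

Let $X$ be the formal group over $\Z_p$ with logarithm $\sum_{i\ge0}x^{p^{2i}}/(-p)^i$. It is the formal group of a supersingular elliptic curve, so it has perfect alternating Weil pairings $e_{p^m}$. Over $k$, its endomorphism ring is the maximal order $\cO_D=R[F]$ of the quaternion division algebra $D$. Here $F(x)=x^p$ and $F^2=-p$, and the Teichm\"uller lift of $\zeta\in k$ acts by $x\mapsto\zeta x$. Let $\Gamma\subset D^\times$ be the group of elements of reduced norm one.

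Let $A=R/p^j$. Consider the following functors on $A$-algebras:
\[ T=\varprojlim X[p^m],\qquad \tX=\varprojlim_pX=\bigcup_mp^{-m}T. \]
By rigidity of quasi-isogenies, $D^\times$ acts on $\tX$. The pairings $e_{p^{2m}}$ on $p^{-m}T/p^mT\cong X[p^{2m}]$ combine to give a $\Gamma$-invariant alternating pairing $\psi:\tX\times\tX\to\mu_{p^\infty}$. For $a\in\Q_p$ we write $\psi(x,y)^a=\psi(ax,y)$.

Over $k$ we have $\cO(\tX)=k[[x^{1/p^\infty}]]$, and $p^{-m}T$ is cut out by $x^{p^{2m}}$. After rescaling $\psi$ by a unit, we have
\begin{equation}\label{eq:delta}
\delta(x,y):=\psi(x,y)^p=\prod_{i\in\Z}\AH\big(x^{p^i}y^{p^{1-i}}\big)^{(-1)^i}=1+xy^p-x^py+\cdots,
\end{equation}
where $\AH$ is the Artin--Hasse exponential. Indeed, the product is the determinant pairing of \cite[\S2.10]{Wei}, so it equals $\psi^a$ for some $a\in\Q_p^\times$. Its restriction to $p^{-1}T$ is non-trivial and factors through $X[p]$, which forces $a\in p\Z_p^\times$.

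Let $H$ be a finite flat commutative group scheme over $A$ of $p$-power order $h^2$, with a perfect alternating pairing $\Psi$. A \emph{$\Psi$-representation} is a finite free $A$-module with invertible operators $U_t$, defined functorially for all points $t$ of $H$, such that $U_tU_{t'}=\Psi(t,t')^{1/2}U_{t+t'}$. We recall the Stone--von Neumann theorem in this setting \cite{Mum,Shin}.

\begin{lemma}\label{Lem:SvN}
Any two $\Psi$-representations of rank $h$ are isomorphic, and the isomorphism is unique up to $A^\times$.
\end{lemma}
\begin{proof}
Such representations are modules over the twisted group algebra $\mathcal A=\cO(H)^*$, which has rank $h^2$. Conjugation by $U_t$ acts on $\mathcal A$ as multiplication by the character $\Psi(t,\cdot)$. Since $\Psi$ is perfect, a two-sided ideal of $\mathcal A\otimes k$ is an $\cO(H)$-submodule. It is therefore also stable under translations, and so it is zero or everything. Hence $\mathcal A\to\End(N)$ is an isomorphism for any such representation $N$, and the lemma follows by Morita equivalence.
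\end{proof}

Let $S_A=\cO(\tX^n)$, with coordinates $x_1,\dots,x_n$, and consider the local cohomology module
\[ \omega_A=H^n_{(x_1,\dots,x_n)}(S_A). \]
It is flat over $A$, and its formation commutes with reduction modulo powers of $p$. For $A=k$ we write simply $S$ and $\omega$. Then $\omega$ has as a basis the monomials $x_1^{-a_1}\cdots x_n^{-a_n}$ with $0<a_i\in\Z[1/p]$.

Give $\tX^{2n}$ the alternating pairing $\Psi(t,t')=\prod_i\psi(t_i,t'_{i^*})$. For $t=(a,a')\in\tX^n\times\tX^n$, define an operator on $\omega_A$ by
\[ (U_t\phi)(x)=\prod_i\psi(x_i+a_i/2,\,a_i')\cdot\phi(x+a). \]
Then $U_tU_{t'}=\Psi(t,t')^{1/2}U_{t+t'}$. The submodule $\omega_A^{(m)}$ fixed by $p^mT^{2n}$ is free of rank one over $\cO(p^{-m}T^n/p^mT^n)$, generated by the class of $1/\prod_i[p^m](x_i)$. These submodules exhaust $\omega_A$, and Lemma \ref{Lem:SvN} applies to $\omega_A^{(m)}$ with $H=p^{-m}T^{2n}/p^mT^{2n}$.

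For a skew-symmetric $n\times n$ matrix $c$, let $\nu(c)\in\G$ be the unipotent element that acts by $(a,a')\mapsto(a,a'-ca)$. We regard $\SL_n(\Q_p)$ as a subgroup of the Siegel Levi subgroup of $\G$.

\begin{proposition}\label{Prop:weil}
There is a smooth action of $\G\times\Gamma$ on $\omega_A$, compatible with changing $j$, such that $gU_tg^{-1}=U_{gt}$. The group $\SL_n(\Q_p)\times\Gamma$ acts by substitution in $x$, and $\nu(c)$ acts as multiplication by $\prod_{i<l}\psi(x_i,x_l)^{c_{il}}$.
\end{proposition}
\begin{proof}
Say that an automorphism $\rho$ of $\omega_A$ \emph{implements} $g$ if $\rho U_t\rho^{-1}=U_{gt}$ for all $t$. An automorphism implementing the identity preserves each $\omega_A^{(m)}$, so it is a scalar by Lemma \ref{Lem:SvN}. A direct computation shows that substitution implements $\GL_n(\Q_p)\times\Gamma$, and that the stated multiplication implements $\nu(c)$. By Lemma \ref{Lem:SvN}, each $g\in\mathrm O_{2n}(\Z_p)$ is implemented on every $\omega_A^{(m)}$, uniquely up to a scalar. Rescaling successively makes these operators compatible. By the Iwasawa decomposition, all of $\mathrm O_{2n}(\Q_p)$ is implemented.

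We obtain a central extension of $\G$ by $A^\times$ which splits over $\SL_n(\Q_p)$. The kernel of the universal central extension of $\G$ is generated by the Steinberg symbols of a single root \cite[\S\S6--7]{Ste}. Hence our extension splits, and the splitting is unique because $\G$ is perfect.

Uniqueness gives compatibility with changing $j$. It shows that $\Gamma$ commutes with $\G$, and that an operator implementing $g\in\mathrm O_{2n}(\Q_p)$ normalises $\G$ as $g$ does. The splitting agrees with the given formulas on the perfect group generated by $\SL_n(\Q_p)$ and the $\nu(c)$. Finally, $\Gamma$ and the $\nu(c)$ act smoothly. Hence every root subgroup acts smoothly, and open subgroups of the root subgroups generate an open subgroup of $\G$.
\end{proof}

Our theta lift is the smooth $\G$-representation $\pi=\omega^\Gamma$.

\begin{lemma}\label{Lem:nonzero}
We have $\pi\neq0$ and $\pi^\G=0$.
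\end{lemma}
\begin{proof}
An element of $\Gamma$ acts by $x\mapsto\zeta x+O(x^p)$, with $\zeta^{p+1}=1$. It multiplies the polar parts $x^{-1}$, $x^{-2}$ and $x^{-p}$ by $\zeta^{-1}$, $\zeta^{-2}$ and $\zeta$ respectively. So any product of blocks of the forms $x_1^{-1}x_2^{-p}$ and $x_1^{-2}x_2^{-p}x_3^{-p}$, using each variable once, is invariant. For the second claim, $\operatorname{diag}(-p,-p^{-1},1,\dots,1)\in\SL_n(\Q_p)$ permutes the monomial basis of $\omega$ in infinite orbits.
\end{proof}

We also need a model for the dual of $\omega$. Let
\[ M=\{f\in\cO(\tX_k^{2n}):f(t+\ell)=\Psi(\ell,t)^{1/2}f(t)\text{ for all }\ell\in T^{2n}\}. \]
By flat descent, $M$ is free of rank one over $\cO(X_k^{2n})=k[[t_1,\dots,t_{2n}]]$. Put $M_m=M/(t_1^{p^{2m}},\dots,t_{2n}^{p^{2m}})M$, the module of restrictions to $p^{-m}T^{2n}$.

\begin{lemma}\label{Lem:lattice}
There is an isomorphism $\omega^\vee\cong M$ which identifies $(\omega^{(m)})^\vee$ with $M_m$. Under it, an element $h$ of a pro-$p$ subgroup of $\Spin_{2n}(\Z_p)\times\Gamma$ acts by $f\mapsto f\circ h^{-1}$.
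\end{lemma}
\begin{proof}
The operators $f(t)\mapsto\Psi(s,t)^{1/2}f(t+s)$ make $M_m$ into a $\Psi^{-1}$-representation of the same rank as $(\omega^{(m)})^\vee$. Moreover, $M_m$ is the space of $p^mT^{2n}$-coinvariants of $M_{m+1}$. So Lemma \ref{Lem:SvN} gives isomorphisms $(\omega^{(m)})^\vee\cong M_m$, which can be rescaled to be compatible. By the same lemma, the two actions of $h$ differ by a character with values in $k^\times$. This character is trivial on pro-$p$ groups.
\end{proof}

\section{The Root Lemma}\label{Sec:root}

Write $x_\alpha:\Q_p\to\G$ for the root subgroups, and fix a root $\beta$. Every smooth $k$-representation of $\G$ is a module over the valuation ring
\[ \cV=k[[z^{1/p^\infty}]],\qquad\text{where }(1+z)^a\text{ acts as }x_\beta(pa). \]
This point of view comes from Colmez's work on $\GL_2(\Q_p)$ \cite{Col}. A $\cV$-module $W$ is \emph{almost finitely generated} if, for every $\epsilon\in\Z[1/p]_{>0}$, the module $z^\epsilon W$ lies in a finitely generated submodule. The following result holds, with the same proof, for any simply connected, simply laced, almost simple Chevalley group of rank at least two.

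\begin{proposition}[Root Lemma]\label{Prop:root}
Let $\sigma$ be a smooth $k$-representation of $\G$ with $\dim\sigma^\G<\infty$. Let $J\le G(1)$ be a subgroup which contains $x_\beta(p)$, centralises $x_\beta(\Q_p)$, and is normalised by $\Theta=\beta^\vee(1+p\Z_p)$. If $\sigma^J$ is almost finitely generated over $\cV$, then $\sigma$ is admissible.
\end{proposition}
\begin{proof}
The group $\Theta$ acts on $\cV$ through $1+z\mapsto(1+z)^{a^2}$. Consider $\cV/z$-modules $W$ with a smooth semilinear action of an open subgroup of $\Theta$. Call $W$ \emph{small} if $z^\epsilon W^{\Theta'}$ is finite-dimensional for every $\epsilon>0$ and every small enough open subgroup $\Theta'$.

\textbf{Step 1:} The module $\cV/\fb$ is small for each ideal $\fb\ni z$.

This is Tate's normalised trace argument. Put $\cV_i=k[[z^{1/p^i}]]$, and choose $\gamma\in\Theta'$ acting by $1+z\mapsto(1+z)^{1+p^s}$ with $s\ge1$. For any $i_0$, the ring $\cV$ is the completed direct sum of $\cV_{i_0}$ and the spaces
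\[ (1+z)^{b/p^i}\,\cV_{i-s},\qquad i>i_0,\quad 0<b<p^s,\quad p\nmid b. \]
Write $\cV_{i-s}=k[[y]]$ with $y=z^{p^{s-i}}$. For $f\in k[[y]]$ we have $\gamma f\equiv f\bmod y^2f$, and
\[ (\gamma-1)\big((1+z)^{b/p^i}f\big)=(1+z)^{b/p^i}\big((1+y)^b\gamma f-f\big). \]
So $\gamma-1$ preserves this summand and raises valuations on it by exactly $p^{s-i}$.

We may assume that $z^{2\epsilon}\notin\fb$. Choose $c$ with $z^{c+\epsilon}\in\fb\subseteq(z^c)$. Then choose $i_0$ so large that $p^{s-i_0}\le\epsilon$ and all the summands are stable under $z^c$. An element that is $\gamma$-invariant modulo $\fb$ then lies in $\cV_{i_0}+z^{c-\epsilon}\cV$. Hence $z^{2\epsilon}(\cV/\fb)^\gamma$ lies in the image of $z^{2\epsilon}\cV_{i_0}$, which is finite-dimensional.

\textbf{Step 2:} Every almost finitely generated $W$ is small.

Each $z^\epsilon$ is fixed modulo $z$ by an open subgroup of $\Theta$. It follows that an extension $W$ of a small module $W_2$ by a small module $W_1$ is small. Indeed, a subspace of finite codimension in $z^\epsilon W^{\Theta'}$ lies in $W_1^{\Theta''}$ for some open $\Theta''$, so $z^{2\epsilon}W^{\Theta'}$ is finite-dimensional.

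A finitely generated module has generators fixed by an open subgroup. It is therefore an iterated extension of modules $\cV/\fb$, and so it is small. In general, $z^\epsilon W^{\Theta'}\subseteq W_1^{\Theta''}$ for some finitely generated $W_1$ and some open $\Theta''$. So again $z^{2\epsilon}W^{\Theta'}$ is finite-dimensional.

\textbf{Step 3:} The space $\sigma^{G(1)}$ is finite-dimensional.

We have $\sigma^{G(1)}\subseteq(\sigma^J)^\Theta$, and $x_\beta(p^{-1})-1$ acts as $z^{1/p^2}$. By Step 2, the element $x_\beta(p^{-1})$ fixes a subspace of finite codimension in $\sigma^{G(1)}$. Integral representatives of the Weyl group normalise $G(1)$ and permute the roots transitively. So a subspace of finite codimension is fixed by $x_\alpha(p^{-1})$ for all $\alpha$. By the commutator relations, it is fixed by every $x_\alpha(p^{-i})$. It therefore lies in $\sigma^\G$. Since $G(1)$ is an open pro-$p$ subgroup, $\sigma$ is admissible.
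\end{proof}

\section{Admissibility of the Theta Lift}\label{Sec:adm}

We apply the Root Lemma with $x_\beta(a)=\nu(a(e_{12}-e_{21}))$, so that $1+z$ acts on $\omega$ as multiplication by $\delta(x_1,x_2)$. Let $J$ be generated by $x_\beta(p\Z_p)$ and the following three groups:
\begin{itemize}
\item the first congruence subgroup $H$ of $\SL_2(\Z_p)$, acting on $x_1,x_2$;
\item the group $L$ of substitutions $x_l\mapsto x_l+a_lx_1+b_lx_2$, for $l\ge3$ and $a_l,b_l\in p\Z_p$;
\item the group $L'\cong\Z_p^{2n-4}$ of elements $\nu(c)$ with generators acting as multiplication by $\delta(x_i,x_l)$, for $i\le2<l$.
\end{itemize}
The group $H$ normalises $L$ and $L'$, and these two commute modulo $x_\beta(p\Z_p)$. The group $J$ satisfies the conditions of the Root Lemma.

Let $C=\mathbb C_p$ and $\varpi=\zeta_p-1$. Embed $\cV$ in $\cO_C^\flat$ by $1+z\mapsto(\zeta_p,\zeta_{p^2},\dots)$, so that $\cO_C^\flat/z=\cO_C/\varpi$. Below, ``almost'' refers to the maximal ideal of $\cO_C$. Almost finitely generated $\cO_C$-modules are closed under subquotients and extensions \cite[\S2]{Sch13}. We write $H^i_c$ for \'etale cohomology with compact supports \cite[Chapter 5]{Hub}, and $\mathbb D$ for the open disc $|u-1|<1$ over $C$.

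\subsection{A Finiteness Lemma}

We use the following consequence of Zavyalov's theorem on almost coherence of nearby cycles and his almost proper mapping theorem \cite{Zav}. \emph{If a rigid space $\cZ$ is proper over the closed unit polydisc with coordinates $y_1,\dots,y_s$, then each $H^i(\cZ,\cO^+/p)$ is an almost coherent $\cO_C\langle y_1,\dots,y_s\rangle$-module.} The same then holds for $\cO^+/\varpi$, which has a right resolution by copies of $\cO^+/p$.

\begin{lemma}\label{Lem:finite}
Let $u=(u_1,\dots,u_s):\cZ\to\mathbb D^s$ be a proper map of rigid spaces. Let $\cK$ be the Koszul complex of $u_1-1,\dots,u_s-1$ on $\cO^+/\varpi$. Then each $H^i_c(\cZ,\cK)$ is almost finitely generated over $\cO_C$.
\end{lemma}
\begin{proof}
Take $\lambda\in C$ with $0<|\lambda|<1$, and let $\cZ_\lambda$ be the locus where all $|u_i-1|\le|\lambda|$. Outside $\cZ_\lambda$, some $u_i-1$ locally divides $\lambda$, so $\lambda$ kills the cohomology sheaves of $\cK$ there. The closure of $\cZ_\lambda$ is quasi-compact. It has almost the same cohomology as $\cZ_\lambda$, because $\cO^+/\varpi$ is almost isomorphic to an overconvergent sheaf. Hence the kernel and cokernel of
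\[ H^i_c(\cZ,\cK)\longrightarrow H^i(\cZ_\lambda,\cK) \]
are killed by $\lambda^{s+2}$.

On $\cZ_\lambda$, let $\cK'$ be the Koszul complex of the functions $y_i=(u_i-1)/\lambda$. There are maps between $\cK$ and $\cK'$ in both directions whose composites are $\lambda^s$. The groups $H^i(\cZ_\lambda,\cK')$ are almost coherent over $\cO_C\langle y\rangle$ and are killed by every $y_i$. So they are almost finitely generated over $\cO_C$. Thus $H^i_c(\cZ,\cK)$ agrees with an almost finitely generated module up to torsion killed by a power of $\lambda$, with exponent depending only on $s$. Now let $|\lambda|\to1$.
\end{proof}

\subsection{The Drinfeld Half Plane}

Let $\cM$ be the perfectoid space over $C^\flat$ of points $x\in\tX^n$ with $\delta(x_1,x_2)=1+z$. We identify it with its untilt over $C$, so that $\cO^{\flat+}/z=\cO^+/\varpi$.

\begin{lemma}\label{Lem:compare}
The groups $H^i_c(\cM,\cO^+/\varpi)$ are almost zero for $i<n-1$. For $i=n-1$ there is a $\Gamma\times J$-equivariant almost isomorphism with $\omega[z]\otimes_\cV\cO_C^\flat$.
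\end{lemma}
\begin{proof}
Let $S'$ be the $z$-adic completion of $S\otimes_\cV\cO_C^\flat$. It is perfect and $z$-torsion-free, so its generic fibre $\overline\cM$ for the $z$-adic topology is affinoid perfectoid. The space $\cM$ is the open subset of $\overline\cM$ where all the $x_i$ are topologically nilpotent. Its complement is
\[ \partial=\bigcap_{\epsilon>0}\ \bigcup_i\{|x_i|\ge|z|^\epsilon\}. \]
Thus $R\Gamma_c(\cM)$ is the fibre of $R\Gamma(\overline\cM)\to R\Gamma(\partial)$, and $R\Gamma(\partial)$ is the colimit of the cohomologies of these quasi-compact open sets.

Let $I\subseteq\{1,\dots,n\}$. By \cite[\S\S6--7]{Sch12}, the cohomology of $\cO^{\flat+}/z$ on the rational subset $\{|x_i|\ge|z|^\epsilon\text{ for }i\in I\}$ is almost $S'[(z^\epsilon/x_i)^{1/p^\infty}:i\in I]/z$, placed in degree zero. As $\epsilon\to0$, the colimit is almost $(S'/z)[x_i^{-1}:i\in I]$. Taking the \v Cech complex gives an almost isomorphism
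\[ R\Gamma_c(\cM,\cO^+/\varpi)\cong R\Gamma_{(x_1,\dots,x_n)}(S/z)\otimes_\cV\cO_C^\flat. \]
It is induced by specialisation to $\operatorname{Spec}S'/z$, so it is equivariant. The local cohomology of $S$ is $\omega$, concentrated in degree $n$. The lemma now follows from the sequence $0\to S\xrightarrow{z}S\to S/z\to0$.
\end{proof}

Define a rigid space over $C$ by
\[ \cY=\{(\ell,u_3,\dots,u_n)\in\PP^1\times(\mathbb D^2)^{n-2}:\log u_l\in\ell\text{ for all }l\}. \]
It is proper over $\mathbb D^{2n-4}$. Let $\cY_\Omega$ be the part lying over $\Omega=\PP^1\setminus\PP^1(\Q_p)$, and let $\cY_\partial$ be its closed complement.

\begin{lemma}\label{Lem:torsor}
There is an $H$-equivariant pro-\'etale $\Gamma\times L$-torsor $\cM\to\cY_\Omega$, given on the last coordinates by $u_l=(\delta(x_1,x_l)^\sharp,\delta(x_2,x_l)^\sharp)$.
\end{lemma}
\begin{proof}
This is the duality between the Lubin--Tate and Drinfeld towers \cite[\S\S6--7]{SW}, with $n-2$ additional sections. We recall the description on the Fargues--Fontaine curve. There $\tX$ is the space of sections of $\cE=\cO(1/2)$, and $\delta$ is the determinant $\cE\times\cE\to\cO(1)$. The section $1+z$ of $\cO(1)$ has a simple zero at the point $\infty$ given by $C$. The value of a section $w$ of $\cO(1)$ at $\infty$ is $\log w^\sharp$.

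So for a point of $\cM$, the map $y\mapsto(\delta(x_1,y),\delta(x_2,y))$ identifies $\cE$ with the subbundle $\cE_\ell\subset\cO(1)^2$ of sections whose value at $\infty$ lies in a certain line $\ell$. Conversely, $\cE_\ell$ has determinant $\cO(1)$, and it contains two distinguished sections, spanning $(1+z)\cO^2$. It is isomorphic to $\cE$ exactly when $\ell\in\Omega$. Over $\Omega$, the isomorphisms that respect determinants form a pro-\'etale $\Gamma$-torsor.

Hence $\cM/\Gamma$ parametrises a point $\ell\in\Omega$ together with $n-2$ sections $w_l$ of $\cO(1)^2$ satisfying $\log w_l^\sharp\in\ell$. The group $L$ multiplies the coordinates of the $w_l$ by elements of $(1+z)^{p\Z_p}$. This group is the kernel of $w\mapsto w^\sharp$, so the quotient by $L$ is $\cY_\Omega$.
\end{proof}

\begin{theorem}\label{Thm:adm}
The representation $\pi$ is admissible.
\end{theorem}
\begin{proof}
By Lemma \ref{Lem:torsor}, the generators of $L'$ act on $\cO^+/\varpi$ as multiplication by the $2n-4$ coordinates $u$. This action is defined on all of $\cY$. The complex $\cK=R\Gamma(L',\cO^+/\varpi)$ on $\cY$ is $H$-equivariant, and it is the Koszul complex of Lemma \ref{Lem:finite}. By Lemma \ref{Lem:compare} and the Hochschild--Serre spectral sequence, there is an $H$-equivariant almost isomorphism
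\[ H^{n-1}_c(\cY_\Omega,\cK)\cong\omega[z]^{\Gamma\times L\times L'}\otimes_\cV\cO_C^\flat. \]
Consider the exact sequence of smooth $H$-representations
\[ H^{n-2}_c(\cY,\cK)\to H^{n-2}_c(\cY_\partial,\cK)\to H^{n-1}_c(\cY_\Omega,\cK)\to H^{n-1}_c(\cY,\cK). \]
The outer terms are almost finitely generated by Lemma \ref{Lem:finite}.

The group $H$ has finitely many orbits on $\PP^1(\Q_p)$. By base change, the second term is the sum, over orbit representatives $\ell$, of the smooth inductions of $H^{n-2}_c(\cY_\ell,\cK)$ from the stabiliser of $\ell$. Lemma \ref{Lem:finite} applies to the fibre $\cY_\ell$, so the $H$-invariants of the second term are almost finitely generated.

Since $H$ is topologically finitely generated, $H^1(H,W)$ is a subquotient of a finite power of $W$ for any smooth $W$. It follows that the $H$-invariants of the third term are almost finitely generated. These invariants are almost $\pi^J\otimes_\cV\cO_C^\flat$. By faithful flatness, $\pi^J$ is almost finitely generated over $\cV$. The theorem follows from Lemma \ref{Lem:nonzero} and the Root Lemma.
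\end{proof}

This is the step where we need invariants for the whole of $\Gamma$. A non-trivial representation of $\Gamma$ would give a local system on $\Omega$ that does not extend to $\PP^1$.

\section{The Characteristic Variety}

By Theorem \ref{Thm:adm}, $N=\pi^\vee$ is a finitely generated $kG$-module. We study $\Ch(N)$ away from the following hypersurface. For each non-zero skew-symmetric $n\times n$ matrix of rank two over $\F_p$, choose a skew-symmetric lift $c$ over $\Z_p$. Let $e$ be the number of these matrices, and put
\[ f=\prod_c\big(\nu(p^2c)-1\big)\in kG. \]
Let $f'$ be the conjugate of $f$ by the element $(a,a')\mapsto(a',a)$ of $\mathrm O_{2n}(\Z_p)$. Let $g\in\gr kG$ be the symbol of $ff'$. It has degree $2e$.

\subsection{The Lower Bound}\label{Sub:lower}

Write $t^{(p^i)}$ for the coordinatewise power of $t$, and put $b_i=\langle t,t^{(p^i)}\rangle\in k[t]$. Let $\cD\subset\mathbb A^{2n}$ be the cone $b_0=b_1=b_2=0$. Define a graded homomorphism $\mu:\gr kG\to k[t]$ by
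\[ \mu(c)=\langle t,c\,t^{(p)}\rangle^p\qquad(c\in\g). \]

\begin{lemma}\label{Lem:DL}
The sequence $b_0,b_1,b_2$ is regular. The polynomial $\mu(g)$ is non-zero on each irreducible component of $\cD$, and the image of each component in $\operatorname{Spec}\gr kG$ has dimension $2n-3$.
\end{lemma}
\begin{proof}
Let $0\neq v\in\F_p^{2n}$. Under the bilinear form, the differentials of $b_0,b_1,b_2$ and $\langle v,t\rangle$ are $2t,t^{(p)},t^{(p^2)}$ and $v$. If these are dependent, then $t$ lies in an $\F_p$-rational subspace of dimension at most $3$. So $\cD\cap v^\perp$ has dimension at most $\max(2n-4,3)=2n-4$. It follows that $\cD$ is pure of dimension $2n-3$, and that no component lies in a rational hyperplane.

Up to sign, $\mu(g)$ is a product of $p$th powers of expressions $\lambda\lambda'^p-\lambda^p\lambda'$, where $\lambda,\lambda'$ are independent rational linear forms. Each such expression is a product of non-zero rational linear forms. This proves the claim about $\mu(g)$.

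Up to Frobenius, the map defined by $\mu$ is $t\mapsto t\wedge t^{(p)}$. At a general point of a component, the plane $P$ spanned by $t$ and $t^{(p)}$ is not rational. Then $P\cap P^{(p)}$ is the line through $t^{(p)}$. Hence $t\wedge t^{(p)}$ determines $t$ up to a $(p+1)$st root of unity, and the map is generically finite on each component.
\end{proof}

Filter $M$ by the powers of $(t_1,\dots,t_{2n})$. A choice of generator identifies $\gr M$ with $k[t]$. Let $\cO_D^0$ be the set of elements of $\cO_D$ of trace zero, and let $\Gamma'=\exp(p^2\cO_D^0)$. This is a uniform open normal subgroup of $\Gamma$.

\begin{lemma}\label{Lem:symbols}
The module $M$ is topologically free over $k\Gamma'$. For the induced filtration on the coinvariants,
\[ \gr(M_{\Gamma'})=B:=k[t]/(b_0^{p^2},b_1^p,b_2^p), \]
and $\gr kG$ acts on $B$ through $\mu$.
\end{lemma}
\begin{proof}
Let $h_a=\exp(p^2a)$, with $a\in\g$ or $a\in\cO_D^0$. For $t\in p^{-2}T^{2n}$ we have $h_a^{-1}t-t\in T^{2n}$. So by Lemma \ref{Lem:lattice}, $h_a$ acts on $M_2$ as multiplication by
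\[ \Psi(t,at)^{p^2/2}=Q_a^{\,p},\qquad\text{where }Q_a=\prod_i\delta(t_i,(at)_{i^*})^{1/2}. \]
Also, $h_a$ acts semilinearly on $M$ and fixes each $t_i$ modulo $(t_1^{p^4},\dots,t_{2n}^{p^4})$. Hence $h_a$ is multiplication by a power series that agrees with $Q_a^p$ in degrees less than $p^4$, plus an operator raising the filtration by at least $p^4-1$.

We compute $Q_a$ from \eqref{eq:delta}. For $a=c\in\g$ we get $Q_c=1+\langle t,ct^{(p)}\rangle+\cdots$. So $h_c-1$ has symbol $\mu(c)$, of degree $p(p+1)$.

Next, $\cO_D^0=\Z_p\eta\oplus RF$, where $\eta$ is a Teichm\"uller unit with $\eta^p=-\eta$. We find $Q_\eta=1-\eta b_1+\cdots$. For $a=\zeta F$ with $\zeta\in k^\times$, only the factors $i=0,1,2$ of \eqref{eq:delta} contribute in degrees at most $p^2+1$. In these degrees,
\[ Q_{\zeta F}\equiv\prod_i\AH(\zeta t_i^pt_{i^*}^p)^{-1/2}+\zeta^pb_2. \]
In the same range, the product is a polynomial in $\zeta$ of degree less than $p$, with linear term $-\tfrac12\zeta b_0^p$. Since $p(p^2+1)<p^4-1$, the elements
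\[ y_0=\sum_{\zeta\in k^\times}\zeta^{-p}h_{\zeta F},\qquad y_1=h_\eta-1,\qquad y_2=\sum_{\zeta\in k^\times}\zeta^{-1}h_{\zeta F} \]
have symbols equal to non-zero multiples of $b_0^{p^2}$, $b_1^p$ and $b_2^p$ respectively.

The $y_i$ form a basis of the augmentation ideal of $k\Gamma'$ modulo its square. So the monomials $y_0^{a_0}y_1^{a_1}y_2^{a_2}$ form a topological basis of $k\Gamma'$. By Lemma \ref{Lem:DL}, $k[t]$ is free over $k[b_0^{p^2},b_1^p,b_2^p]$. Lift a homogeneous basis of $B$ to elements $m_i\in M$. The leading forms of the elements $y_0^{a_0}y_1^{a_1}y_2^{a_2}m_i$ then form a basis of $k[t]$. Hence $M=\prod_ik\Gamma'\,m_i$ and $\gr(M_{\Gamma'})=B$.
\end{proof}

\begin{lemma}\label{Lem:acyclic}
We have $H^1(\Gamma,\omega)=0$, and $N$ embeds in $M_{\Gamma'}$ as a $kG$-module.
\end{lemma}
\begin{proof}
Since $p\ge5$, the group $\Gamma$ has no element of order $p$, so it has finite cohomological dimension. Let $i$ be maximal such that $H^i(\Gamma,\omega\otimes E)\neq0$ for some finite-dimensional smooth representation $E$. This functor of $E$ is right exact. So, by Shapiro's lemma, the corestriction $H^i(\Gamma',\omega\otimes E)\to H^i(\Gamma,\omega\otimes E)$ is onto. By Lemma \ref{Lem:symbols}, $\omega\otimes E$ is injective over $\Gamma'$, and therefore $i=0$. In particular, the trace $\omega^{\Gamma'}\to\omega^\Gamma$ is onto. Its dual is the required embedding.
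\end{proof}

\begin{proposition}\label{Prop:lower}
For every non-zero submodule $N'\subseteq N$, the variety $\Ch(N')$ contains an irreducible variety of dimension $2n-3$ on which $g$ does not vanish identically.
\end{proposition}
\begin{proof}
Take $0\neq m\in N'\subseteq M_{\Gamma'}$, with leading form $\bar m\in B$. If $\xi\in kG$ kills $m$, then $\mu(\gr\xi)\bar m=0$. The ring $B$ is a complete intersection, so the annihilator of $\bar m$ lies in a minimal prime. Hence $\Ch(kG\,m)$ contains the image of an irreducible component of $\cD$. Now apply Lemma \ref{Lem:DL}.
\end{proof}

\subsection{The Upper Bound}\label{Sub:upper}

The filtration on $N$ induced from $M$ need not be a good filtration, because $t\mapsto t\wedge t^{(p)}$ is not finite on $\cD$. So Lemma \ref{Lem:symbols} does not bound $\Ch(N)$ from above. We show that this defect is confined to the hypersurface $g=0$.

Regard $f$ as an element of $S$, and let $\fa\subset S$ be the ideal generated by the elements $\delta(x_i,x_l)^p-1$. These are the images of elements $\nu(p^2c)-1$ of $\m$. By a \emph{point} we mean a tuple $(x_1,\dots,x_n)$ of elements of positive valuation in a complete perfect field over $k$ with a real valuation $v$. We write $v(\fa)$ for the least valuation of the generators of $\fa$.

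\begin{lemma}\label{Lem:val}
At every point, $v(f)+p^8v(x_i)\ge(e+1)\,v(\fa)$ for all $i$.
\end{lemma}
\begin{proof}
Put $w(y,y')=v(\delta(y,y')-1)$. By \eqref{eq:delta}, $w(y,y')\ge\min(v(y),v(y'))$. We claim that if $y'\neq0$ has maximal valuation in its coset $y'+\Q_py\subset\tX$, and $y\neq0$, then
\begin{equation}\label{eq:reduced}
w(y,y')^2\le p^4\,v(y)\,v(y').
\end{equation}
Replacing $y$ by $[p]y$ multiplies both sides by $p^2$, so we may assume that $p^{-1}<v(y')/v(y)\le p$. In this range, all other terms of \eqref{eq:delta} have valuation greater than the smaller of the valuations of $yy'^p$ and $y^py'$. These two terms cancel only if $v(y'-ay)>v(y')$ for some $a\in\F_p^\times$, which contradicts maximality. So $w(y,y')\le pv(y)+v(y')$, and \eqref{eq:reduced} follows.

We may assume $v(\fa)<\infty$. The numbers $v(\fa)$ and $v_1=\min_iv(x_i)$ are invariant under $\GL_n(\Z_p)$. Change basis so that $v(x_1)=v_1$, and so that each other $x_l$ has maximal valuation in $x_l+\Z_px_1$. It then has maximal valuation in $x_l+\Q_px_1$ as well. Reorder so that $v(x_2)\le v(x_3)\le\cdots$. By \eqref{eq:reduced},
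\[ v(\fa)^2\le p^2w(x_1,x_2)^2\le p^6\,v_1\,v(x_2)\le p^6\,v_1\,w(x_2,x_3). \]
So either $v(\fa)\le p^8v_1$, or $w(x_2,x_3)\ge2v(\fa)$.

Every factor of $f$ has valuation at least $v(\fa)$, so the lemma holds in the first case. In the second case, $\delta(x_2,x_3)^p$ is the image of $\nu(p^2c')$ for some $c'$ that is congruent modulo $p$ to one of our chosen matrices $c$. The factor of $f$ attached to $c$ then has valuation at least $2v(\fa)$.
\end{proof}

\begin{lemma}\label{Lem:BS}
Let $a\ge1$, and let $h\in S$ satisfy $v(h)\ge(a+n)v(\fa)$ at every point. Then $h$ kills every element of $\omega$ that is killed by $\fa^a$.
\end{lemma}
\begin{proof}
Let $I=(x_1,\dots,x_n)$, and suppose that $\phi\in\omega$ is killed by $\fa^a$ and by $I^s$. Approximate $h$ and the generators of $\fa$ modulo $I^{s(a+n)}$ by elements of a regular local ring $S_0=k[[x_1^{1/p^i},\dots,x_n^{1/p^i}]]$. Let $h_0$ be the approximation to $h$. Let $\fb\subset S_0$ be generated by the approximate generators and the monomials of degree $s$ in the $x_i$.

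Every discrete valuation centred on the maximal ideal of $S_0$ defines a point, and satisfies $v(h_0)\ge(a+n)v(\fb)$. Since $\fb$ is primary to the maximal ideal, $h_0$ is integral over $\fb^{a+n}$. By the Brian\c con--Skoda theorem for regular rings of dimension $n$ \cite{LS}, we get $h_0\in\fb^a$. So $h\in\fa^a+I^s$, and $h\phi=0$.
\end{proof}

\begin{proposition}\label{Prop:upper}
The open subset $\{g\neq0\}$ of $\Ch(N)$ has dimension at most $2n-3$.
\end{proposition}
\begin{proof}
Let $q=p^{2i}$ be large, and let $\pi_q\subset\pi$ be the subspace killed by $\m^{(2e+1)q-n}$. We estimate the rank of $f^qf'^q$ on $\pi_q$ in two ways.

Let $\phi\in\pi_q$. Since $f'^q\in\m^{eq}$, the vector $f'^q\phi$ is killed by $\fa^{(e+1)q-n}$. By Lemmas \ref{Lem:val} and \ref{Lem:BS}, the vector $f^qf'^q\phi$ is killed by $x_l^{p^8q}$ for every $l$. This says that it is fixed by the operators $U_{(0,a')}$ with $a'\in p^mT^n$, where $m=i+4$. In the same way, $f'^qf^q\phi$ is fixed by the operators $U_{(a,0)}$ with $a\in p^mT^n$.

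These two vectors are equal. Indeed, $f^q$ and $f'^q$ lie in the group algebra of $G^q$, and $[G^q,G^q]\subseteq G^{q^2}$ acts trivially on $\pi_q$ once $q\ge2e+1$. Thus
\[ f^qf'^q\pi_q\subseteq\omega^{(m)}\cap\omega^{\Gamma'}. \]
The space on the right is dual to $(M_m)_{\Gamma'}$. By Lemma \ref{Lem:symbols}, its dimension is at most that of the part of $B$ of degree less than $2np^{2m}$. So the rank is $O(q^{2n-3})$.

On the other hand, the transpose of $f^qf'^q$ acts on $\pi_q^\vee=N/\m^{(2e+1)q-n}N$ as an element of $kG$ with symbol $\pm g^q$, of degree $2eq$. Let $\bar N$ be the quotient of $\gr N$ by its $g$-power torsion. Then the rank is at least
\[ \sum_{a<q-n}\dim\big(g^q\gr_aN\big)\ge\sum_{a<q-n}\dim\bar N_a. \]
The last sum grows like $q^{\dim\bar N}$, and the support of $\bar N$ is the closure of $\Ch(N)\cap\{g\neq0\}$. Comparing the two estimates proves the proposition.
\end{proof}

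\subsection{The Final Step}\label{Sub:final}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Put $r=2n-3$ and $s=\dim G-r$. By Lemma \ref{Lem:acyclic} and d\'evissage, $\varprojlim_j\omega_{R/p^j}^\Gamma$ is $p$-adically complete and $p$-torsion-free, with reduction $\pi$. It is therefore the unit ball of a unitary Banach representation of $\G$, which is admissible by Theorem \ref{Thm:adm}. Its dual $\mathbf N$ is a finitely generated $p$-torsion-free $RG$-module with a compatible action of $\G$, and $\mathbf N/p=N$.

\textbf{Step 1:} The module $\Ext^s_{KG}(\mathbf N[1/p],KG)$ has dimension $r$.

By Propositions \ref{Prop:lower} and \ref{Prop:upper}, $\Ch(N)$ has an irreducible component of dimension $r$. Let $\mathfrak p\subset\gr kG$ be its prime ideal, which has height $s$. For a finitely generated left or right $kG$-module $E$, let $\ell(E)$ be the length of $(\gr E)_{\mathfrak p}$, possibly infinite. This function is additive in short exact sequences, and $0<\ell(N)<\infty$.

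There is a spectral sequence from $\Ext^i_{\gr kG}(\gr N,\gr kG)$ converging to $\gr\Ext^i_{kG}(N,kG)$ \cite{Bjo}. After localising at $\mathfrak p$, local duality shows that it is concentrated in degree $s$. So $\ell(\Ext^i_{kG}(N,kG))$ equals $\ell(N)$ for $i=s$, and is zero otherwise.

Put $\mathbf E^i=\Ext^i_{RG}(\mathbf N,RG)$. We have exact sequences
\[ 0\to\mathbf E^i/p\to\Ext^i_{kG}(N,kG)\to\mathbf E^{i+1}[p]\to0. \]
If $\mathbf E$ is finitely generated with $p$-torsion-free quotient $\mathbf E_{\rm tf}$, and $\ell(\mathbf E/p)<\infty$, then additivity gives
\[ \ell(\mathbf E/p)=\ell(\mathbf E[p])+\ell(\mathbf E_{\rm tf}/p). \]
Taking $i=s-1$ gives $\ell(\mathbf E^s[p])=0$. Taking $i=s+1$ gives $\ell(\mathbf E^{s+1}/p)=0$, and hence $\ell(\mathbf E^{s+1}[p])=0$. Taking $i=s$ now gives $\ell(\mathbf E^s_{\rm tf}/p)=\ell(N)>0$. Therefore $d(\mathbf E^s[1/p])\ge r$. The reverse inequality is the Auslander condition for $KG$.

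\textbf{Step 2:} The module $\mathbf N[1/p]$ has a $\G$-stable submodule of dimension $r$.

Let $\Delta_i$ be the largest submodule of $\mathbf N[1/p]$ of dimension at most $i$. Since $KG$ is Auslander regular, $\Delta_r/\Delta_{r-1}$ embeds in $\Ext^s(\Ext^s(\mathbf N[1/p],KG),KG)$, with cokernel of dimension at most $r-2$ \cite{Bjo}. By Step 1, this double $\Ext$ has dimension $r$. Hence $d(\Delta_r)=r$. Canonical dimension is unchanged on passing to an open subgroup, so $\Delta_r$ does not depend on the choice of the compact open subgroup $G\subset\G$. It is therefore stable under $\G$.

\textbf{Step 3:} Conclusion.

Canonical dimension is also preserved by induction from open subgroups, and by finite extension or restriction of scalars. So Step 2 and \cite[Theorem A]{AW13} prove part 2 of the theorem.

Every non-zero submodule of $\Delta_r$ has dimension $r$, by Proposition \ref{Prop:lower} applied to the reduction of its intersection with $\mathbf N$. Choose a non-zero $\G$-stable submodule $\Delta\subseteq\Delta_r$ of least multiplicity. If $\Delta'\subseteq\Delta$ is non-zero and $\G$-stable, then $d(\Delta/\Delta')<r$. So $\Delta/\Delta'$ is finite-dimensional by \cite[Theorem A]{AW13}. It has a $\G$-stable lattice, and $\G$ has no non-trivial finite quotients, so $\G$ acts on it trivially.

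Thus $\Delta'$ contains the $KG$-submodule $\Delta_{\min}$ generated by all $(h-1)\Delta$ with $h\in\G$. This submodule is $\G$-stable and non-zero, and it has no proper non-zero $\G$-stable submodule. By \cite{ST}, it is dual to a topologically irreducible admissible unitary Banach representation of $\G$, of dimension $r$. This proves part 1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:ss}]
Reduce an invariant unit ball of this representation modulo $p$, and extend scalars to $\overline\F_p$. We obtain an admissible smooth representation $\sigma$ of dimension $2n-3$. The quotient $\sigma/\sigma^\G$ is non-zero and admissible, and it has no $\G$-invariants because $\G$ is perfect. So it has a non-trivial irreducible subrepresentation $\tau$, of dimension at most $2n-3$.

Suppose that $\tau$ is not supersingular. By Abe's classification \cite{Abe}, $\tau$ is either induced from a proper parabolic subgroup $P$, or is the generalised Steinberg representation attached to such a subgroup. In both cases its dimension is at least $\dim\G/P\ge2n-2$, which is a contradiction.
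\end{proof}

\end{document}
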